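# Polynomial vector fields whose orbit spaces are exotic ℝ⁴'s

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnol'd asked whether an exotic $\mathbb R^4$ can be the orbit space of a polynomial vector field on $\mathbb R^5$. We prove that it can, and that infinitely many diffeomorphism types occur. In particular, there are infinitely many polynomial vector fields on $\mathbb R^5$, with integer coefficients, that are topologically equivalent to a constant field but pairwise smoothly inequivalent.

## 1. Introduction

If $R$ is an exotic $\mathbb R^4$, then $R\times\mathbb R$ is diffeomorphic to $\mathbb R^5$. Hence $R$ is the orbit space of a smooth vector field on $\mathbb R^5$. The opening question of Arnol'd's problem list [1, p. 251] asks whether an exotic $\mathbb R^4$ arises in this way from a polynomial, or trigonometric polynomial, vector field.

The question motivated the papers [3, 4, 7]. Calcut, Gompf and McCarthy [4] found quadratic fields on $\mathbb R^{2n+1}$ with orbit space $\mathbb CP^n$. Gompf [7] produced many further manifold quotients and families of exotic flows, all in the $C^\infty$ category. To my knowledge, no polynomial or rational field with an exotic $\mathbb R^4$ as its orbit space was known. Approximating a smooth example on compact sets does not help, because the orbit space depends on the behavior of the field at infinity.

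A *section* of a vector field on $\mathbb R^5$ is a properly embedded transverse hypersurface $S$ that every maximal integral curve meets at exactly one time. After the field is rescaled to be complete, its flow gives a diffeomorphism $S\times\mathbb R\to\mathbb R^5$. So the orbit space, with its quotient smooth structure, is $S$.

Let $D\subset B^4$ be a smooth slice disk. Attach the Casson handle $CH^+$, which has one positive double point at each stage, to a $0$-framed meridian in the exterior of $D$. Let $R_D$ be the interior of the result. The following facts are known.

- $R_D$ is homeomorphic to $\mathbb R^4$ (Freedman [6]).
- $R_D$ is exotic for a ribbon disk of the $(-3,-3,3)$ pretzel knot (Bižaca–Gompf [2]).
- $R_D$ is exotic whenever $\partial D$ is a nontrivial knot. The standard ribbon disks for $T_{2,n}\#T_{2,-n}$, with $n\ge3$ odd, give pairwise nondiffeomorphic manifolds (Eli–Hom–Lidman [5, Theorem 1.1 and Corollary 1.2]).

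**Theorem 1.** *For every slice disk $D$ there is a nowhere vanishing polynomial vector field on $\mathbb R^5$, with integer coefficients, that has a section diffeomorphic to $R_D$. The field becomes complete after division by a positive polynomial.*

Combining this with the facts above gives an affirmative answer to the polynomial question.

**Corollary 2.** *Infinitely many pairwise nondiffeomorphic exotic $\mathbb R^4$'s are orbit spaces of polynomial vector fields on $\mathbb R^5$. For each of these fields, some homeomorphism of $\mathbb R^5$ takes the orbits to parallel lines, but no $C^1$ diffeomorphism does. No $C^1$ diffeomorphism takes the orbits of one field to those of another.*

Arnol'd also asked for the field to be written down explicitly. Formula (2) below gives its form, but I have not computed its degree or coefficients. I do not know whether every exotic $\mathbb R^4$ occurs. The trigonometric variant is discussed in the closing remark.

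The proof has two independent parts. Sections 4 and 5 turn the periodic structure of $CH^+$ into a flow that is eventually periodic in two variables and whose orbit space survives uniformly small perturbations. Section 3 replaces such a flow by a rational one in the same dimension. The main idea there is that a rational field can rotate orbits through an angle proportional to a coordinate $s$ as they cross a thin wall. Seen in the rotated frame, a field independent of $s$ behind the wall becomes periodic in $s$.

## 2. Stable sections

Write $\mathbb R^5=\mathbb R^3\times\mathbb R^2$, with coordinates
$$y=(t,z)\in\mathbb R\times\mathbb C,\qquad z=re^{i\theta},\qquad p=(s,h).$$
Norms are Euclidean and vector fields are smooth. A field is *horizontal* if its $p$-components vanish. Its *$y$-support* is the closure of the projection of its support to $\mathbb R^3$.

An object is *eventually periodic* if it is invariant under $s\mapsto s+1$ for $s\gg0$ and under $s\mapsto s-1$ for $s\ll0$, and likewise in $h$. Over a compact set of $y$'s, every germ of such an object is a translate of its germ at a point of a fixed compact set. Thus bounds and strict inequalities hold uniformly there. We use this repeatedly.

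A field $X$ is *admissible* if:

- it is eventually periodic;
- $X-\partial_t$ has compact $y$-support;
- there is a continuous $1$-form $\lambda$ on $\mathbb R^3$ with $\lambda(X)>0$ on all of $\mathbb R^5$.

A bounded field $X$ *stably presents* a manifold $R$ if, for some $\delta>0$, every field $X'$ with $\sup|X'-X|<\delta$ has a section diffeomorphic to $R$. This property is open in the uniform norm. It is preserved under multiplication by a smooth function bounded between positive constants. It is also preserved by diffeomorphisms $\Phi$ with $D\Phi$ and $D\Phi^{-1}$ bounded.

Theorem 1 follows from the next two results.

**Theorem 3.** *If an admissible field stably presents $R$, then some complete field $W$ has a section diffeomorphic to $R$ and is the quotient of an integer polynomial field by a positive polynomial.*

**Theorem 4.** *Every $R_D$ is stably presented by an admissible field.*

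We need two elementary lemmas. The first is a form of classical first-order averaging.

**Lemma 5.** *Let $X$ stably present $R$, and let $\ell$ be a linear form. Let $\xi_1,\dots,\xi_m$ be fields with $\xi_i\ell=0$, such that $X\ell=1$ on their supports. Suppose $X$ and the $\xi_i$ are bounded in $C^1$. For each $b$ there is $\epsilon>0$ such that*
$$X'=X+\sum_i C_i'(\ell)\,\xi_i$$
*stably presents $R$ whenever the smooth functions $C_i$ satisfy $|C_i|\le\epsilon$ and $|C_i'|\le b$.*

*Proof.* Put $\Phi(x)=x+\sum C_i(\ell(x))\xi_i(x)$. This map preserves each level hyperplane of $\ell$ and is uniformly $C^1$-close to the identity on it. Moreover,
$$D\Phi=I+N+O(\epsilon),\qquad N=\sum C_i'(\ell)\,\xi_i\otimes d\ell,\qquad N^2=0.$$
So for small $\epsilon$, $\Phi$ is a diffeomorphism, and $D\Phi^{\pm1}$ is bounded independently of $\epsilon$. We have $D\Phi\,X=X'+O(\epsilon)$. Since $\ell\circ\Phi=\ell$, we also have $X'\circ\Phi=X'+O(\epsilon)$. Hence $\Phi^*X'=X+O(\epsilon)$. ∎

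**Lemma 6.** *Let $X$ be bounded and let $f$ be smooth. Let $\Lambda_\pm$ be continuous functions that are smooth on each of finitely many closed slabs, bounded by levels of $h$, that cover $\mathbb R^5$. Suppose all three functions have bounded gradients and, for some $c>0$:*

1. *$Xf\ge c$ on $\{f=0\}$;*
2. *on $\{f\le0\}$, $\Lambda_-$ is bounded above and $X\Lambda_-\ge c$;*
3. *on $\{f\ge0\}$, $\Lambda_+$ is bounded below and $X\Lambda_+\ge c$.*

*Then $X$ stably presents $\{f=0\}$.*

*Proof.* A field uniformly close to $X$ is complete and satisfies the inequalities with $c/2$. By the second condition, no forward orbit stays in $\{f\le0\}$. By the third, no backward orbit stays in $\{f\ge0\}$. So every orbit meets $\{f=0\}$. By the first, it does so transversally and only once. ∎

## 3. From periodic fields to polynomial fields

We prove Theorem 3. Let $X$ be admissible and stably present $R$. Steps 1–3 modify $X$ while preserving the property of stably presenting $R$. Step 4 constructs $W$.

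### Step 1. Localizing the dependence on $p$

Let $K$ be the $y$-support of $X-\partial_t$. Let $X_0$ be the horizontal, $p$-independent field given by the $\mathbb R^3$-component of $X(y,0)$.

For $y_0\in K$, all linear forms on $\mathbb R^3$ close to $\lambda_{y_0}$ are positive on $X$, and hence on $X_0$, over a neighborhood of $y_0$. Choosing three independent such forms at each point, we cover $K$ by finitely many open parallelepipeds $Q_j$ with the following property. Each face of $Q_j$ lies in a level set of a linear form that is positive on $X$ and $X_0$ over a neighborhood of $\overline{Q_j}$.

We use two operations.

- **Normalization.** Given one of these forms $\ell$ and a cutoff $\chi(y)\in[0,1]$ supported in its neighborhood, divide each field $U\in\{X,X_0\}$ by $1-\chi+\chi\,U\ell$.
- **Interpolation.** Replace $X$ by $(1-\varphi)X+\varphi X_0$, where $\varphi(y)\in[0,1]$.

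Both preserve the positivity conditions, eventual periodicity, and the equality $X=X_0$ wherever it holds. Normalization preserves stable presentation.

Consider a closed face lying in $\{\ell=\ell_0\}$. Normalize so that $X\ell=X_0\ell=1$ over a neighborhood of it. Take a cutoff $\varphi_0$ supported there and equal to $1$ near the face. Apply Lemma 5 to $\xi=\varphi_0(X_0-X)$, where $C'$ takes values in $[0,1]$, equals $1$ near $\ell_0$, and has very small support. This is an interpolation, and afterwards $X=X_0$ over a neighborhood of the face.

Treat all the faces in turn. Then the $y$-support of $X-X_0$ is a compact subset of the union of the disjoint open sets $Q_j\setminus\bigcup_{i<j}\overline{Q_i}$. Normalize once more in each of these sets. We obtain finitely many disjoint bounded open sets $O_j$ and linear forms $\ell_j$ such that
$$X\ell_j=X_0\ell_j=1\quad\text{over }O_j,$$
and $X-X_0$ has compact $y$-support in $\bigcup O_j$. The field $X_0$ is still horizontal, independent of $p$, and equal to $\partial_t$ for large $|y|$.

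### Step 2. Helical fields

A *phase* is a function
$$\Theta(p)=\pi\sum_{i=1}^4\alpha_i\frac{q_i}{\sqrt{d_i}},\qquad \alpha_i\in\mathbb Q,$$
where the pairs $(q_i,d_i)$ are $(s,1)$, $(h,1)$, $(s,1+s^2)$ and $(h,1+h^2)$. Derivatives of phases are bounded.

Let $\mathcal P$ be the uniform closure of the complex span of the functions $e^{i\Theta}$. It is an algebra. By the Stone–Weierstrass theorem, it contains every function of
$$\Big(e^{2\pi is},\ e^{2\pi ih},\ \tfrac{s}{\sqrt{1+s^2}},\ \tfrac{h}{\sqrt{1+h^2}}\Big)$$
that is continuous on $T^2\times[-1,1]^2$. In particular, it contains the first derivatives of phases and all continuous eventually periodic functions of $p$.

Fix $O=O_j$ and $\ell=\ell_j$. A *box* is an open subset of $O$ with coordinates $(w,\ell)\in\mathbb D\times I$ in which $X_0=\partial_\ell$. Here $\mathbb D\subset\mathbb C$ is an open disk centered at $0$, and $I$ is an open interval. Every point of $O$ lies in a box. Over a box, put
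$$H_\Theta(w,\ell,p)=(e^{i\Theta(p)}w,\ell,p).$$
A *helical field* is a field $H_\Theta^*\zeta$, extended by zero, where $\zeta$ is independent of $p$, has compact $y$-support in the box, and satisfies $\zeta\ell=0$. Helical fields are bounded in $C^1$.

**Lemma 7.** *Every eventually periodic field $\xi$ with compact $y$-support in $O$ and $\xi\ell=0$ is a uniform limit of finite sums of helical fields.*

*Proof.* Let $\mathcal H$ be the vector space of such limits. By a partition of unity, assume that $\xi$ is supported over one box. Each of its components is a uniform limit of sums of functions
$$c(\ell)\operatorname{Re}\big(\psi(w)e^{i\Theta}\big),\qquad c\in C_c^\infty(I),\quad \psi\in C_c^\infty(\mathbb D,\mathbb C).$$

First consider the horizontal field $\dot w=c(\ell)\psi(w)e^{-i\Theta}$. If $\psi$ is a complex multiple of a radial bump function on a small disk in $\mathbb D$, this field is helical for the box over that disk. Sums of such bumps are uniformly dense in $C_c(\mathbb D,\mathbb C)$. Thus $\mathcal H$ contains all horizontal fields $\dot w=c(\ell)\psi(w)g(p)$ with $g\in\mathcal P$.

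Next take $\zeta=c(\ell)\varphi(|w|)\operatorname{Re}(w)\,\partial_s$, where $\varphi$ is a cutoff. With $J$ denoting the generator of rotation,
$$H_\Theta^*\zeta=c(\ell)\varphi(|w|)\operatorname{Re}(we^{i\Theta})\,\big(\partial_s-(\partial_s\Theta)J\big).$$
The horizontal part lies in $\mathcal H$. Therefore
$$c(\ell)\varphi(|w|)\operatorname{Re}(we^{i\Theta})\,\partial_s\in\mathcal H.$$

Given $\psi$, choose $\varphi(|w|)=1$ on a centered disk whose interior contains $\operatorname{supp}\psi$. For small $\epsilon$, the function $w'=w+\epsilon\psi(w)$ is another box coordinate, so the last display also holds with $w'$ in place of $w$. Subtracting gives $c(\ell)\operatorname{Re}(\psi e^{i\Theta})\partial_s\in\mathcal H$. The same argument applies to $\partial_h$. ∎

### Step 3. Separating the helical fields

By openness and Lemma 7, we may assume that over each $O_j$ we have $X=X_0+\sum_{i=1}^m\xi_i$ with the $\xi_i$ helical. Choose smooth $1$-periodic functions $c_i$ of mean $1$, supported modulo $1$ in disjoint open intervals. Apply Lemma 5 with $C_i'(\ell)=c_i(N\ell)-1$ and $N$ large. This replaces $X$ over $O_j$ by
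$$X_0+\sum_i c_i(N\ell)\,\xi_i.$$
The sum splits into finitely many helical fields whose boxes are pairwise disjoint. Do this for every $j$. Over each resulting box, $X=H_\Theta^*(X_0+\zeta)$, and elsewhere $X=X_0$.

Identify each box with $\mathbb R\times\mathbb C$ by an orientation-preserving, rotation-equivariant diffeomorphism that puts the $y$-support of $\zeta$ inside the open unit ball. The closed balls of radius $3$ in these charts are disjointly embedded in $\mathbb R^3$. By the disk theorem [10], a compactly supported diffeomorphism of $\mathbb R^3$ turns these embeddings into translations by integer vectors. Pushing $X$ forward, we reach the following normal form.

> There are disjoint balls $U_k=\{|y-y_k|\le3\}$ with $y_k\in\mathbb Z^3$, phases $\Theta_k$, and a $p$-independent field $Z$ equal to $\partial_t$ for large $|y|$. Over $U_k$ we have $X=H_{\Theta_k}^*Z$, where rotation is about the line through $y_k$ parallel to the $t$-axis. Elsewhere $X=Z$. On each shell $1\le|y-y_k|\le3$, the field $Z$ is horizontal and rotation invariant, so $X=Z$ there too.

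### Step 4. The rational field

Let $\eta,\epsilon\in(0,1)$ be small rational numbers. All constants below are independent of them.

By the Stone–Weierstrass theorem on $S^3=\mathbb R^3\cup\{\infty\}$, there is a $p$-independent field $Z'$ with $|Z'-Z|\le\eta$ whose components lie in $\mathbb Q[y,(1+|y|^2)^{-1}]$. Let $J_k$ be the affine field generating the rotation of $U_k$. Put
$$P_k=4-|y-y_k|^2,\qquad \rho=1+|p|^2,\qquad \kappa=\rho/\epsilon,\qquad \sigma(v)=\frac2\pi\int_{-\infty}^v\frac{du}{(1+u^2)^2}.$$
With $\alpha_{ki}$ the coefficients of $\Theta_k$, define
$$\Psi_k(P,p)=\pi\sum_i\alpha_{ki}\frac{q_i}{\sqrt{d_i}}\,\sigma\big(\sqrt{d_i}\,\kappa P\big).$$
This function passes rapidly from $0$ to $\Theta_k$ as $P$ crosses $0$. Its $P$-derivative is rational:
$$g_k(P,p)=\partial_P\Psi_k=\sum_i\frac{2\alpha_{ki}\,q_i\,\kappa}{(1+d_i\kappa^2P^2)^2}.\tag{1}$$
Our field is
$$W=Z'+\sum_kT_k,\qquad T_k=g_k(P_k,p)\,(Z'P_k)\,J_k.\tag{2}$$
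It is a rational field with rational coefficients and positive denominators.

We record the estimates we need. The functions $\partial_p(q_i/\sqrt{d_i})$ and $(q_i/\sqrt{d_i})\,\partial_p\log(\sqrt{d_i}\,\kappa)$ are bounded. Both $|v\sigma'(v)|$ and $|\sigma(v)-1_{v>0}|$ are at most $C\min(1,|v|^{-3})$. Hence, everywhere,
$$|\partial_p\Psi_k|\le C,\qquad |g_k|\le C\rho^{1/2}\kappa.\tag{3}$$
Where $|P|\ge1$, we have $|g_k|\le C\rho^{1/2}\kappa^{-3}P^{-4}$ and
$$\Psi_k-1_{P>0}\,\Theta_k=O(\epsilon^3)\quad\text{in }C^1.\tag{4}$$
Since $|Z'P_k|\,|J_k|\le C(4+|P_k|)$, it follows that
$$|T_k|\le C\rho^{1/2}\kappa^{-3}\le C\epsilon^3\qquad\text{where }|P_k|\ge1.\tag{5}$$

Choose a cutoff $\beta$ equal to $1$ on $[0,5/2]$ and to $0$ near $3$. Define a diffeomorphism $H$ of $\mathbb R^5$ to be the identity off the balls and, over $U_k$, the rotation through the angle
$$\vartheta=\beta(|y-y_k|)\,\Psi_k(P_k,p).$$
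It is a diffeomorphism because $J_k\vartheta=0$. We claim that, uniformly on $\mathbb R^5$,
$$H^*W=X+O(\eta+\epsilon^2).\tag{6}$$

Where $|y-y_k|\ge5/2$ for all $k$, estimate (4) shows that $H$ is $O(\epsilon^3)$-close to the identity in $C^1$. There (6) follows from (5).

Now suppose $|y-y_k|\le5/2$. For any field $U$,
$$H^*U=\operatorname{Rot}_{-\vartheta}\big[U-(U\vartheta)J_k\big]\circ H,\tag{7}$$
where $\operatorname{Rot}$ is the Euclidean rotation of vectors. By (3) and (5), each $T_j$ with $j\ne k$ contributes at most
$$C\rho^{1/2}\kappa\cdot\rho^{1/2}\kappa^{-3}\le C\epsilon^2.$$
For $U=Z'+T_k$ we have
$$U\vartheta=g_k\,Z'P_k+\partial_p\Psi_k\cdot Z'p,$$
where $Z'p$ is the pair of $p$-components of $Z'$. So the large term $T_k$ cancels exactly in (7). Using (3), we obtain
$$H^*W=\operatorname{Rot}_{-\vartheta}\big[Z-(\partial_p\Psi_k\cdot Zp)J_k\big]\circ H+O(\eta+\epsilon^2).$$
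If $|y-y_k|\ge1$, then $Zp=0$ and $Z$ is rotation invariant, so the main term is $Z=X$. If $|y-y_k|\le1$, then (4) shows that the main term is $H_{\Theta_k}^*Z+O(\epsilon^3)$. This proves (6).

For small $\eta$ and $\epsilon$, the field $H^*W$ is bounded, hence complete, and has a section diffeomorphic to $R$. Therefore $W$ is also complete and has such a section. Taking a common denominator proves Theorem 3. ∎

## 4. The Casson handle as a sublevel set

In this section we work in $\mathbb R^4$ with coordinates $x=(t,z,s)$. Let $\iota$ be the reflection $t\mapsto-t$.

**Proposition 8.** *For each slice disk $D$ there are eventually periodic functions $F_1,F_2$ and fields $Y,V$ on $\mathbb R^4$, and positive constants $L,M,t_0$, with the following properties. Write $Y'=Y+V$.*

*(a) Outside $\{|t|\le L-1,\ |z-3|\le1\}$ we have $F_1=F_2=t$, $Y=\partial_t$ and $V=0$. Also $\{F_2\le-L\}=\{t\le-L\}$.*

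*(b) $\iota_*Y=-Y$, and $F_1(x)>F_1(\iota x)$ when $t(x)>0$.*

*(c) For $|t|\le t_0$ we have $Y=\partial_t$, $\partial_tF_1=1$ and $V(t+Mr)\ge0$.*

*(d) $VF_1=0$. The fields $Y$ and $Y'$ have the same zero set, and off it $YF_1>0$ and $Y'F_2>0$. At every zero, $tF_2>0$.*

*(e) $\{F_2<0\}$ is diffeomorphic to $R_D$.*

*Proof.* We use standard Kirby calculus [8, Chapters 5 and 6], and Milnor's methods for rearranging critical points and altering gradient-like fields [9, Theorem 4.1 and Lemma 4.7]. All choices are locally finite and eventually periodic, so these methods apply as in the compact case.

**The handle slides.** Let $\mathbb H=\{t\le0\}$, which is a $4$-ball minus a boundary point. For $n\ge0$, put
$$N_n=[-20,0]\times\{|z-3|^2+(s-n)^2\le1/16\}.$$
Choose disks $B_n\subset N_n$, properly embedded in $\mathbb H$, such that $B_0$ is a copy of $D$ and the others are translates of one trivial disk. Let $E$ be the exterior of $\bigcup B_n$. In Kirby notation, $E$ is the exterior of $D$ with a dotted circle $\partial B_n$ added for each $n\ge1$. We recover $\mathbb H$ from $E$ by attaching $2$-handles with cocores $B_n$, along $0$-framed meridians $m_n$.

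Let $m_n'$ be the $0$-framed connected sum of $m_n$ with the Whitehead curve around the next dotted circle $\partial B_{n+1}$, with the clasp prescribed by $CH^+$. Attaching $2$-handles to $E$ along the $m_n'$ gives the standard diagram of $CH^+$ attached to the exterior of $D$ (see [8, Chapter 6] or [5, Figure 1]). Its interior is $R_D$.

Changing one crossing of the clasp turns $m_n'$ into a curve isotopic to $m_n$, and changes its framing by $\pm2$. A second crossing change, in a small curl, restores the framing. A self-crossing change is a band sum with a $0$-framed meridian of the curve itself. Thus the framed curve $m_n'$ is a band sum of $m_n$ with two meridians of $m_n$.

These two meridians can be taken to bound parallel copies $A_n^1,A_n^2$ of the cocore $B_n$, and their framings extend over those disks. The moves for index $n$ take place near the union of $m_n$, a second meridian of $\partial B_{n+1}$, and a connecting arc. Hence the bands can be chosen disjoint, eventually periodic, and contained in $\{|z-3|<1\}$. Write $A=\bigcup A_n^i$ and $B=\bigcup B_n$.

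**A symmetric gradient field.** A regular neighborhood of $\partial\mathbb H\cup A\cup B$ is a collar with one $2$-handle for each disk. We can therefore choose a function $F$ on $\mathbb H$, negative in the interior, and its gradient $Y$ for a suitable metric, such that:

- $F=t$ and $Y=\partial_t$ near $\partial\mathbb H$ and outside $\bigcup N_n$;
- the critical points in $F^{-1}[-8,0]$ are nondegenerate, of index $2$ and value $-1$;
- their ascending disks are exactly the components of $A$ and $B$.

Nothing is required of the critical points below $-8$. Extend to $\mathbb R^4$ by $F\circ\iota=-F$ and $\iota_*Y=-Y$. Denote the critical points belonging to $A$ and $B$ by $a^-$ and $b^-$, and their mirror images by $a^+$ and $b^+$.

Choose $\mu:\{t=0\}\to[-2,2]$, supported in $\bigcup N_n$, equal to $-2$ near $\partial A$ and to $2$ near $\partial B$. Extend it over $F^{-1}(-8,8)$ to be constant on trajectories, with value $-2$ on trajectories to or from $a^\pm$ and value $2$ on those to or from $b^\pm$. The extension is smooth and $\iota$-invariant.

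Take an even cutoff $\beta$, supported in $(-8,8)$ and equal to $1$ near $[-1,1]$, with $0\le\beta\le1$ and $|\beta'|<1/2$. Set
$$F_1=F+\mu\,\beta(F).$$
Then $YF_1=(1+\mu\beta'(F))\,YF$ is positive off the zeros of $Y$. Also $F_1-F_1\circ\iota=2F$, which proves (b). Near $t=0$ we have $F_1=t+\mu(z,s)$. The new critical values are
$$F_1(a^-)=-3,\qquad F_1(a^+)=-1,\qquad F_1(b^-)=1,\qquad F_1(b^+)=3.$$

The set $\{F_1\le-2\}$ lies in $\mathbb H$ and agrees with $\mathbb H$ near $A$. It contains all zeros of $Y$ in $\mathbb H$ except the points $b^-$. Sliding along trajectories identifies it with $E$, and identifies the framed descending circles of the points $b^-$ with the $m_n$. The descending circles of the points $a^+$ are $\partial A$. By symmetry, they carry the framings that extend over $A$.

**Performing the slides.** Let $c\in(0,1)$ be a regular value of $\mu|_{t=0}$, and put $\Sigma=F_1^{-1}(c)$. This is obtained from $\partial E$ by surgery on $\partial A$. Our band sums are slides of the $m_n$ over the handles of the points $a^+$. In $\Sigma$, each slide is a finger move along an arc that follows the band and then passes once through the belt circle of the handle.

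Extend these disjoint arcs slightly. Let $v$ be a longitudinal field on tubes around them, pointing against the direction of the finger moves. The finger moves are the time $-1$ map of $uv$, where $u\ge0$ can be supported arbitrarily close to the arcs.

We may assume that $vr>0$ wherever an arc meets $\{t=0\}$. Indeed, $\Sigma$ meets $\{t=0\}$ transversally in the compact surfaces that make up $\{t=0,\ \mu=c\}$. These are disjoint from the $m_n$ and from the belt circles. The function $r$ is nonconstant on each surface, since its level sets in $\{t=0\}$ are connected and noncompact. By an isotopy of $\Sigma$ supported near the surfaces, make the arcs cross them transversally at points where the restriction of $dr$ is nonzero. Then shear parallel to the surfaces to make $vr$ positive at the crossings.

Use the flow of $Y/(YF_1)$ to extend $uv$ to nearby levels of $F_1$. Put
$$V=(YF_1)\,\gamma(F_1)\,uv,$$
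where $\gamma\ge0$ has integral $1$ and is supported near $c$. Then $VF_1=0$. For $Y'=Y+V$, no trajectory joins a point $a^+$ to a point $b^-$, and the framed descending circles of the points $b^-$ in $\partial E$ are the $m_n'$.

If $t_0$ and the supports of $u$ and $\gamma$ are small enough, then $vr$ has a positive lower bound on $\operatorname{supp}V\cap\{|t|\le t_0\}$. So (c) holds for large $M$.

**The second rearrangement.** The only critical points in $F_1^{-1}(-3,3)$ are the points $a^+$ and $b^-$. As before, choose on this set a smooth function $\mu_1$ with values in $[-1,1]$ that is constant on $Y'$-trajectories. Take it equal to $1$ near the points $a^+$, to $-1$ near the points $b^-$, and to $0$ for $|z-3|\ge1$. Choose $\beta_1$ supported in $(-3,3)$ and equal to $3/2$ near $[-1,1]$, with $|\beta_1'|<1$. Put
$$F_2=F_1+\mu_1\beta_1(F_1).$$
Then $Y'F_2>0$ off the zeros. We have $F_2(b^-)=-1/2$ and $F_2(a^+)=1/2$, and the other critical values are unchanged. This proves (d).

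The sublevel set of $F_2$ just above $-3$ is a copy of $E$. The only critical points between that level and $0$ are the points $b^-$. Thus $\{F_2\le0\}$ is $E$ with $2$-handles attached along the $m_n'$, which proves (e). Finally, (a) holds for large $L$. ∎

## 5. An admissible field that stably presents $R_D$

We prove Theorem 4, using the data of Proposition 8. Take a smooth nondecreasing function $j$ with $j=0$ on $(-\infty,0]$ and $j=1$ on $[1,\infty)$. On $\mathbb R^4\times\mathbb R_h$ define
$$\widetilde X=Y_h+t\,\partial_h,\qquad Y_h=(1-j(h))\,\partial_t+j(h)\,Y+j(h-2)\,V.$$
Thus $Y_h$ equals $\partial_t$ for $h\le0$, equals $Y$ for $1\le h\le2$, and equals $Y'$ for $h\ge3$.

We first construct the three functions of Lemma 6 for $\widetilde X$. We then modify the field to make it admissible.

### The section

By (a), (c) and (d), there is $c_0>0$ with $Y'F_2\ge c_0$ on $\{F_2\le0,\ t\ge-t_0\}$. Choose $h_1>3$ and a smooth function $k$ such that
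$$k=-L\ \text{ on }(-\infty,3],\qquad 0<k'\le \frac{c_0}{2L}\ \text{ on }(3,h_1),\qquad k=0\ \text{ on }[h_1,\infty).$$
Put $f=F_2-k(h)$ and $S=\{f=0\}$.

The hypersurface $S$ is a graph over $\{-L<F_2<0\}$, extended at its two boundary levels by the collars $\{t=-L\}\times(-\infty,3]$ and $\{F_2=0\}\times[h_1,\infty)$. Hence
$$S\cong\{F_2<0\}\cong R_D.$$

On $S\cap\{h\le3\}$ we have $\widetilde Xf=1$. On the rest of $S$,
$$\widetilde Xf=Y'F_2-t\,k'(h).$$
This is at least $c_0/2$ when $t\ge0$. When $t<0$, both terms are nonnegative. They cannot both vanish, because a zero of $Y'$ on $S$ has $-L<F_2<0$, and there $k'>0$. So $\widetilde Xf$ has a positive lower bound on $S$.

### The function $\Lambda_-$

For small $\eta>0$, put
$$\Lambda_-=F_2-\eta\max(h-3,0).$$
On $\{f\le0\}$ this is at most $0$. There its derivative along $\widetilde X$ equals $1$ for $h\le3$. For $h\ge3$ the derivative is
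$$Y'F_2-\eta t\ge\min(\eta t_0,\ c_0-\eta L)>0.$$

### The function $\Lambda_+$

We first define a function $G$ on $\{h\le1\}$, where $\iota_*\widetilde X=-\widetilde X$.

Every point of this set lies on an orbit segment $\gamma:[-T,T]\to\{h\le1\}$ with
$$t(\gamma(0))=0,\qquad \gamma(-\tau)=\iota\gamma(\tau),\qquad h(\gamma(\pm T))=1.$$
To see this, note that $\dot t=1$ wherever $|t|\le t_0$ or $h\le0$. While $t\ge t_0$, the coordinate $h$ decreases at rate at least $t_0$ in backward time. So the backward orbit of a point with $t>0$ reaches $t=0$. The forward orbit from $t=0$ reaches $h=1$, because after time $t_0$ it has $\dot h\ge t_0$. Symmetry gives the other half of the segment.

Define $G(\gamma(\tau))$ by interpolating linearly in $\tau$ between $F_1(\gamma(-T))$ and $F_1(\gamma(T))$. For $T\le t_0$, (c) gives $G=F_1$ and $\widetilde XG=1$. For $T>0$, transversality shows that $G$ is smooth, and (b) gives
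$$\widetilde XG=\frac{F_1(\gamma(T))-F_1(\iota\gamma(T))}{2T}>0.$$
Also $G=F_1$ on $\{h=1\}$.

If $|z-3|>1$ or $t^2-2h\ge L^2$, the segment is a parabola along which $Y_h=\partial_t$, and $G=t$ on it. The remaining segments have bounded duration and bounded $(y,h)$. Consequently $G$ is eventually periodic, has bounded gradient, and equals $t$ for large $|y|$. Moreover $\widetilde XG$ has a positive lower bound.

Choose a smooth odd nondecreasing function $e(t)$ equal to $1$ for $t\ge t_0$. Set
$$\Lambda_+=\begin{cases}G,&h\le1,\\ F_1+\eta(h-1)\,e(t),&1\le h\le h_1,\\ F_1+\eta(h_1-1)\,e(t)+\eta(h-h_1),&h\ge h_1.\end{cases}$$
This function is continuous and has bounded gradient. It is bounded below on $\{f\ge0\}$, since $t\ge-L$ there.

For $1\le h\le h_1$, the identity $VF_1=0$ gives
$$\widetilde X\Lambda_+=YF_1+\eta(h-1)\,Y_he+\eta\,t\,e(t).$$
This is $1+O(\eta)$ for $|t|\le t_0$, and at least $\eta t_0$ otherwise.

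For $h\ge h_1$, the condition $f\ge0$ means $F_2\ge0$, and
$$\widetilde X\Lambda_+=YF_1+\eta(h_1-1)\,Y'e+\eta t.$$
This is at least $\eta t_0$ for $t\ge t_0$. On $\{F_2\ge0,\ t\le t_0\}$, the function $YF_1$ has a positive lower bound by (d), and the other terms are $O(\eta)$.

Thus all the inequalities of Lemma 6 hold for small $\eta$.

### Making the field admissible

Choose $L'>\max(L,4)$ so that $Y_h=\partial_t$ and $F_1=F_2=G=t$ outside $K=\{|t|\le L',\ r\le L'\}$. Let $\chi(y)\in[0,1]$ be a compactly supported cutoff equal to $1$ on $K$. Put
$$X=Y_h+\chi\,t\,\partial_h.$$
This field is bounded. Over $K$ nothing has changed. Outside $K$, each of $Xf$, $X\Lambda_-$ and $X\Lambda_+$ equals $1$ plus nonnegative terms on the set where its inequality is required. So Lemma 6 applies to $X$.

It remains to obtain the form $\lambda$, since the $\mathbb R^3$-component of $X$ has zeros. We remove them by passing to a rapidly rotating frame, in the spirit of Wilson's replacement of zeros by closed orbits [12]. For a large $\omega\in2\pi\mathbb N$, put
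$$\Omega(t,z,s,h)=(t,e^{i\omega h}z,s,h),\qquad \widehat X=\Omega_*X.$$
The field $\widehat X$ is eventually periodic and equals $\partial_t$ for large $|y|$. The functions $f$ and $\Lambda_\pm$ are independent of $z$ for $r\ge L'$, so their compositions with $\Omega^{-1}$ still have bounded gradients. By Lemma 6, $\widehat X$ stably presents $R_D$.

Choose $b(r)\in[0,1]$ vanishing near $0$ and equal to $1$ for $r\ge1$. Choose an odd nondecreasing function $e_1(t)$ that vanishes for $|t|\le t_0/2$ and equals $1$ for $t\ge t_0$. Set
$$\lambda=dt+b(r)\big(M\,dr+e_1(t)\,d\theta\big).$$
Then
$$\lambda(\widehat X)\circ\Omega=\big(Y_ht+bM\,Y_hr\big)+b\,e_1(t)\big(Y_h\theta+\omega\chi t\big).$$
Where $Y_h=\partial_t$, this is at least $1$. Elsewhere $b=\chi=1$, and $Y_ht$, $Y_hr$ and $Y_h\theta$ are bounded independently of $\omega$. There are two cases.

- If $|t|\le t_0$, the first summand is at least $1$ by (c). The second is nonnegative for large $\omega$.
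- If $|t|\ge t_0$, the total is at least $\omega t_0-C$.

So $\lambda(\widehat X)>0$ everywhere for large $\omega$, and $\widehat X$ is admissible. This proves Theorem 4. ∎

## 6. Conclusion

*Proof of Theorem 1.* Theorems 3 and 4 give a complete rational field $W$ with a section diffeomorphic to $R_D$. Multiplying $W$ by its positive denominator does not change its orbits or its sections. A field with a section has no zeros. ∎

*Proof of Corollary 2.* Apply Theorem 1 to the disks of [5, Corollary 1.2]. Each resulting foliation is diffeomorphic to the product foliation of $R_D\times\mathbb R$. It is therefore homeomorphic to the product foliation of $\mathbb R^4\times\mathbb R$. A $C^1$ diffeomorphism taking orbits to orbits induces a $C^1$ diffeomorphism of the orbit spaces. Since $C^1$-diffeomorphic smooth manifolds are diffeomorphic, the remaining assertions follow. ∎

**Remark (the trigonometric variant).** Let $M$ be a homotopy $4$-sphere. Then $T^4\#M$ is h-cobordant to $T^4$, so $(T^4\#M)\times S^1\cong T^5$ by the s-cobordism theorem. A trigonometric polynomial field close to the circle direction is transverse to the fibers $T^4\#M$. Its lift to $\mathbb R^5$ has the universal cover of $T^4\#M$ as a section. This cover is an exotic $\mathbb R^4$ for the recently announced exotic $4$-spheres, provided that announcement is correct [11, Corollary 23]. Nothing proved above depends on that announcement.

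## References

1. V. I. Arnol'd, *Problems on singularities and dynamical systems*, in Developments in Mathematics: the Moscow School, Chapman & Hall, 1993, 251–274.
2. Ž. Bižaca and R. E. Gompf, *Elliptic surfaces and some simple exotic $\mathbb R^4$'s*, J. Differential Geom. 43 (1996), 458–504.
3. J. S. Calcut and R. E. Gompf, *Orbit spaces of gradient vector fields*, arXiv:1105.5286.
4. J. S. Calcut, R. E. Gompf and J. D. McCarthy, *On fundamental groups of quotient spaces*, arXiv:0904.4465.
5. S. Eli, J. Hom and T. Lidman, *Distinguishing exotic $\mathbb R^4$'s with Heegaard Floer homology*, arXiv:2601.08767.
6. M. H. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982), 357–453.
7. R. E. Gompf, *Quotient manifolds of flows*, arXiv:1501.00169.
8. R. E. Gompf and A. I. Stipsicz, *4-Manifolds and Kirby Calculus*, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.
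9. J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton Univ. Press, 1965.
10. R. S. Palais, *Extending diffeomorphisms*, Proc. Amer. Math. Soc. 11 (1960), 274–277.
11. A. Verjovsky, *Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids*, arXiv:2612.09805.
12. F. W. Wilson, *On the minimal sets of non-singular vector fields*, Ann. of Math. 84 (1966), 529–536.
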